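\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\wt=\widetilde
\let\wh=\widehat
\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}\def\cQ{{\mathcal Q}}\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\ddj{\dot\Delta_j}
\def\eps{\varepsilon}
\def\la{\lambda}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}

\title[Navier-Stokes equations with bounded data]{The one-dimensional
compressible Navier-Stokes equations with bounded data}
\author{Claude}
\date{Autonomous unpublished manuscript}
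\keywords{Compressible Navier-Stokes, one-dimensional, critical regularity,
nondecaying data, uniform bounds, Glimm-Lax theorem}
\subjclass[2020]{76N10, 35Q30, 35L65}

\begin{document}

\begin{abstract}
We study the barotropic compressible Navier-Stokes equations on the line, in mass
Lagrangian coordinates, near a stable constant state. Danchin proved global
well-posedness for data that are small in critical Besov spaces built on $L^p$,
$2\le p\le4$, and whose low frequencies are small in $\dot B^{-1/2}_{2,1}$.
We show that, for a genuinely nonlinear pressure law, smallness in
$L^\infty\times W^{-1,\infty}$ is enough. No continuity, integrability or limit at
infinity is required, and the solution stays of the size of the data for all time.

For bounded initial velocities, the smallness condition and the $L^\infty$ estimate
are independent of the viscosity. This extends to the physical viscosity the
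$L^\infty$ stability in the Glimm-Lax theorem. Without genuine nonlinearity, we
extend the Besov result to all $1\le p<\infty$, with no $L^2$ assumption.
\end{abstract}
\maketitle

The density $\rho$ and the velocity $u$ of a viscous barotropic fluid filling the
real line obey
\begin{equation}\label{eq:euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+P(\rho))_x=(\mu(\rho)u_x)_x,
\end{equation}
where $P$ and $\mu>0$ are smooth. We work with the mass coordinate $y$, defined by
$dy=\rho\,dx-\rho u\,dt$. The specific volume $\eta=1/\rho$ and the velocity $v$,
seen as functions of $(t,y)$, then solve
\begin{equation}\label{eq:NS}
\left\{\begin{array}{l}
\eta_t-v_y=0,\\[4pt]
v_t+Q(\eta)_y-(\nu(\eta)v_y)_y=0,
\end{array}\right.
\end{equation}
with $Q(\eta)=P(1/\eta)$ and $\nu(\eta)=\mu(1/\eta)/\eta$. We ask which perturbations
of a state $(\bar\eta,0)$ such that $Q'(\bar\eta)<0$ remain small for all time.
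\medbreak

The classical global theory, from Kanel' \cite{Kanel} and Kazhikhov (see \cite{AKM})
to Hoff \cite{Hoff} and Mellet and Vasseur \cite{MV}, allows for large data, but
requires finite energy relative to a reference profile. For small rough data, Liu and
Yu \cite{LiuYu} treated perturbations in $BV\cap L^1$, and Chen, Ha, Hu and Nguyen
\cite{CHHN} lowered the regularity further. These perturbations are localized, too.

Another line of research is guided by the scaling
$(\eta,v)\mapsto(\eta,\ell v)(\ell^2t,\ell y)$, which preserves \eqref{eq:NS} up to
the pressure. In dimension at least two, it was developed in
\cite{D00,CD,CMZ,Haspot}; see \cite{GSY,Adogbo} for recent progress. The
one-dimensional case was settled by Danchin \cite[Thm 1.2]{D26}. He obtained a unique
global solution whenever $a_0=\eta_0-\bar\eta$ and $v_0$ satisfy, for some
$p\in[2,4]$,
\begin{equation}\label{eq:danchin}
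\|(a_0,v_0)\|^\ell_{\dot B^{-1/2}_{2,1}}+\|a_0\|^h_{\dot B^{1/p}_{p,1}}
+\|v_0\|^h_{\dot B^{1/p-1}_{p,1}}\ll1,
\end{equation}
where $\ell$ and $h$ refer to low and high frequencies. The first term makes the
solution decay fast enough for the quadratic part of the pressure to be a perturbation
of the linearized system. For merely bounded data of size $\eps$, this is no longer
so after a time of order $\eps^{-2}$, when viscous shocks have had time to form.
\medbreak

Small bounded data are better understood in the absence of viscosity. For genuinely
nonlinear $2\times2$ systems, Glimm and Lax \cite{GL} constructed global solutions
that remain small in $L^\infty$; see also Bianchini, Colombo and Monti \cite{BCM}.
With an artificial viscosity, one has the invariant regions of Chueh, Conley and
Smoller \cite{CCS}, which do not exclude vacuum, and, for data of small total
variation, the estimates of Bianchini and Bressan \cite{BB}. Neither result applies to
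\eqref{eq:NS} (see \cite[Open Problem 2]{Bressan}). The inviscid limit theorems of
Chen and Perepelitsa \cite{CP} and of Chen, Kang and Vasseur \cite{CKV} proceed
without uniform $L^\infty$ or $BV$ bounds.

The purpose of this paper is to prove a uniform $L^\infty$ bound for \eqref{eq:NS},
and thereby to replace \eqref{eq:danchin} with smallness in
$L^\infty\times W^{-1,\infty}$. To our knowledge, such a bound was not known even for
smooth data.


\section{Results}

We denote by $W^{-1,\infty}$ the space of distributions $g_0+\partial_yg_1$ with
$g_0,g_1\in L^\infty(\R)$, normed by the infimum of
$\|g_0\|_{L^\infty}+\|g_1\|_{L^\infty}$. Let $B$ be a primitive of $\nu$. By a
\emph{solution} of \eqref{eq:NS} with data $(\eta_0,v_0)$, we mean a pair $(\eta,v)$
such that, on bounded time intervals, $\eta$ takes values in a compact subset of
$(0,\infty)$ and $v$ is bounded in $W^{-1,\infty}$, and such that for almost every $t$,
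\begin{equation}\label{eq:weak}
\eta(t)=\eta_0+\partial_y\int_0^tv,\qquad
v(t)=v_0+\partial_y\Bigl(B(\eta(t))-B(\eta_0)-\int_0^tQ(\eta)\Bigr).
\end{equation}
Since $\nu(\eta)v_y=B(\eta)_t$, this is \eqref{eq:NS} integrated in time. Our main
result is the following.

\begin{thm}\label{thm:main}
Assume that
\begin{equation}\label{eq:GNL}
Q'(\bar\eta)<0\andf Q''(\bar\eta)\neq0.
\end{equation}
There exist $\eps_0>0$ and $C$, depending only on $\bar\eta$, $Q$ and $\nu$, such that if
$$\eps:=\|\eta_0-\bar\eta\|_{L^\infty}+\|v_0\|_{W^{-1,\infty}}\le\eps_0,$$
then \eqref{eq:NS} has a unique global solution. For almost every $t>0$, it satisfies
\begin{equation}\label{eq:main}
\|\eta(t)-\bar\eta\|_{L^\infty}+\|v(t)\|_{W^{-1,\infty}}
+\min(1,\sqrt t\,)\|v(t)\|_{L^\infty}\le C\eps.
\end{equation}
If moreover $v_0\in L^\infty$, then
\begin{equation}\label{eq:main2}
\|(\eta(t)-\bar\eta,v(t))\|_{L^\infty}\le C\|(\eta_0-\bar\eta,v_0)\|_{L^\infty}.
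\end{equation}
\end{thm}

\begin{rmk}
Condition \eqref{eq:GNL} holds for all laws $P=A\rho^\gamma$ with $A,\gamma>0$, and
$\nu$ may be any smooth positive function. By Bernstein's inequality and the embedding
$\dot B^{1/p}_{p,1}\hookrightarrow L^\infty$, the number $\eps$ is controlled by the
left-hand side of \eqref{eq:danchin}, for any $p$. In high frequencies, our norm is
still critical. In low frequencies, it asks for boundedness only. Thus the data may
be discontinuous everywhere, have different limits at $\pm\infty$, or be periodic, with
a smallness condition that does not depend on the period.
\end{rmk}

The dilation $(t,y)\mapsto(t/\bar\nu,y/\bar\nu)$ multiplies the viscosity by
$\bar\nu$ and preserves $L^\infty$ norms. Hence Theorem \ref{thm:main} has the
following immediate consequence.

\begin{cor}\label{cor}
Assume \eqref{eq:GNL} and
$\|\eta_0-\bar\eta\|_{L^\infty}+\|v_0\|_{L^\infty}\le\eps_0$. Then, for every
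$\bar\nu>0$, System \eqref{eq:NS} with viscosity $\bar\nu\,\nu(\eta)$ has a unique
global solution, which satisfies \eqref{eq:main2}. The constants $\eps_0$ and $C$ are
independent of $\bar\nu$.
\end{cor}

In particular, the density is bounded from above and from below, uniformly in time and
in the viscosity.
\smallbreak
The theorem of \cite{D26} allows for $Q''(\bar\eta)=0$. We do not know whether Theorem
\ref{thm:main} holds in that case, but the restriction on $p$ and the $L^2$ condition
can still be removed. This is much easier. We use the homogeneous Besov spaces and
dyadic blocks $\ddj$ of \cite[Chap.~2]{BCD}.

\begin{thm}\label{thm:besov}
Assume only that $Q'(\bar\eta)<0$. Let $1\le p<\infty$, and set
$$\|(a,v)\|_{\cX}:=\|a\|_{\dot B^{1/p-1}_{p,1}}+\|a\|_{\dot B^{1/p}_{p,1}}
+\|v\|_{\dot B^{1/p-1}_{p,1}}.$$
If $\|(a_0,v_0)\|_\cX$ is small enough, then \eqref{eq:NS} has a unique global solution
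$(\bar\eta+a,v)$ with data $(\bar\eta+a_0,v_0)$. It satisfies
$(a,v)\in\cC(\R_+;\cX)$ and
\begin{equation}\label{eq:besov}
\sup_{t\ge0}\|(a,v)\|_\cX+\int_0^\infty\!\Bigl(\|v\|_{\dot B^{1/p+1}_{p,1}}
+\sum_j2^{j/p}\min(1,2^j)\|\ddj a\|_{L^p}\Bigr)\le C\|(a_0,v_0)\|_\cX.
\end{equation}
\end{thm}

\begin{rmk}
Uniqueness holds among all solutions of \eqref{eq:weak}, small or not (Proposition
\ref{p:unique}). There is no conflict with the nonuniqueness result of Li, Qu and Zhang
\cite{LQZ}, which concerns solutions of the Eulerian system \eqref{eq:euler} below the
$L^2$ threshold, with a generalized definition of $\rho u^2$.
\end{rmk}

Let us describe the proof of Theorem \ref{thm:main}. Where the solution oscillates by
at most $\la$, each Riemann invariant nearly solves a viscous Burgers equation, with
the energy dissipation as a source. Oleinik's inequality then shows that its one-sided
averages can deteriorate by at most about $\la^{7/6}$ from one dyadic scale to the
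next. As the number of scales is unbounded, the main task is to sum these errors. For
the lower bound, we avoid the summation by a weak form of the invariant region
principle. For the upper bound, which excludes vacuum, we show that errors occur only
near scales at which the solution itself varies. That variation is mostly compressive,
and its total over all scales is therefore controlled.

The idea of combining conservation laws with the spreading of rarefactions comes from
\cite{GL,BCM}. The description of each acoustic mode by a Burgers equation is familiar
from the theory of diffusion waves \cite{LZ}. Other borrowed ideas are pointed out
where they are used.
\smallbreak
Section \ref{s:local} collects local estimates, Section \ref{s:burgers} contains the
comparison with the Burgers equation, and Section \ref{s:pointwise} the pointwise
bounds. Theorems \ref{thm:main} and \ref{thm:besov} are proved in Sections \ref{s:GWP}
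and \ref{s:besov}. The linearized equations are dealt with in the Appendix.


\section{Local estimates}\label{s:local}

Set $a=\eta-\bar\eta$ and $\Sigma(a)=Q(\bar\eta)-Q(\bar\eta+a)$, and regard $\nu$ and
$B$ as functions of $a$, with $B(0)=0$. After rescaling $t$, $y$ and $v$, we have
\begin{equation}\label{eq:sys}
a_t=v_y,\qquad v_t=\sigma_y,\qquad\sigma:=\Sigma(a)+\nu(a)v_y=\Sigma(a)+B(a)_t,
\end{equation}
with $\Sigma'(0)=\nu(0)=1$. Under \eqref{eq:GNL}, we may also assume that
$\Sigma''(0)<0$, by changing $(a,v)$ into $(-a,-v)$ if need be. We put
$c=\sqrt{\Sigma'}$ and $\kappa=\nu/2$, so that $c'<0$ near $0$.

\emph{In Sections \ref{s:local} to \ref{s:pointwise}, $U=(a,v)$ is a smooth solution
of \eqref{eq:sys}, periodic in $y$, on a strip $[T_1,T_2]\times\R$ where}
\begin{equation}\label{eq:standing}
|a|,\ |v|\le M/4.
\end{equation}
The number $M$ is as small as needed, in terms of $\Sigma$ and $\nu$. The constants
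$C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\Sigma$ and
$\nu$. They never depend on the strip, on the period or on derivatives of $U$. Points
of the plane are denoted by $X=(t,y)$, and $\cQ_r(X):=X+(-r,r)^2$. Segments on which
$t$ is constant are called horizontal.

\subsection{The mollified equations}

Let $\varphi_0$ be a smooth probability density on $\R^2$ supported in the ball of
radius $1/2$. We write $\wt F=\varphi_0*\varphi_0*F$ and set
$$d(X):=\|a-\wt a(X)\|_{L^2(\cQ_3(X))},\qquad
R:=\wt\sigma-\Sigma(\wt a)-\nu(\wt a)\wt v_y.$$

\begin{lem}\label{l:d}
We have $\|v-\wt v(X)\|_{L^2(\cQ_1(X))}+\|v_y\|_{L^2(\cQ_1(X))}\lesssim d(X)$. Each
derivative of $\wt U$ of positive order is $O(d)$. The function $R$ and each of its
derivatives are $O(d^2)$.
\end{lem}
\begin{proof}
Let $a_*=\wt a(X)$, and let $V$ satisfy $V_y=v$ and $V_t=\sigma-\Sigma(a_*)$ on
$\cQ_3(X)$. Put $\bar V(y)=\int\zeta V\,dt$, where $\zeta(t)$ is a bump function of
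integral one. From
$$V_t=\Sigma(a)-\Sigma(a_*)+(B(a)-B(a_*))_t\andf\bar V''=-\int\zeta'(a-a_*)\,dt,$$
we see that $V$ is $O(d)$ in $L^2(\cQ_3(X))$, up to an affine function of $y$, which we
subtract. Now $V_t-\nu(a)V_{yy}=\Sigma(a)-\Sigma(a_*)$ with $\nu(a)$ uniformly close to
$1$. The interior $W^{2,1}_2$ estimate shows that $V_y$ and $V_{yy}$ are $O(d)$ in
$L^2(\cQ_1(X))$. This proves the first two assertions. Finally,
$$R=\wt{\Sigma(a)}-\Sigma(\wt a)+\partial_t\bigl(\wt{B(a)}-B(\wt a)\bigr)$$
is unchanged if we subtract from $\Sigma$ and $B$ their first order Taylor polynomials
at $a_*$. This gives the last assertion.
\end{proof}

From now on, $c$ and $\kappa$ are evaluated at $\wt a$. The Riemann invariants
$$w:=\int_0^{\wt a}c+\wt v\andf z:=\int_0^{\wt a}c-\wt v$$
satisfy $|w|,|z|\le M$ and
\begin{equation}\label{eq:riemann}
w_t-cw_y=\bigl(\kappa(w_y-z_y)+R\bigr)_y=-(z_t+cz_y).
\end{equation}
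The reflection $(y,v)\mapsto(-y,-v)$ exchanges $w$ and $z$. Hence every statement
about $w$ has a mirror image for $z$, which we use freely.

\subsection{Weighted estimates}

The next lemma expresses that $a$ and its increments are carried by low frequencies.
We write $\Delta_hF=F(\cdot+h)-F$ for $h\in\R^2$, and consider strips
$S=(t_1,t_2)\times\R$ and $S'=(t_1+20,t_2-20)\times\R$.

\begin{lem}\label{l:low}
For every $\theta>0$, there exist $\delta>0$ and $C_\theta$ with the following
property. Assume that $M\le\delta$, and let $G>0$ be integrable on $S$ with
$|\nabla G|\le\delta G$. Let $b$ be either an increment $\Delta_{h'}a$, or $a-\bar a$
with $\bar a=O(M)$ constant. Then
$$\iint_{S'}G|\Delta_hb|^2\le\theta\iint_SGb^2+C_\theta\iint_{S\setminus S'}Gb^2
\quad\hbox{for all }\ |h|\le10.$$
\end{lem}
\begin{proof}
We have $b_{tt}=(k_1b)_{yy}+(k_2b)_{tyy}$ with $k_i=1+O(\delta)$. Let $\chi$ be the
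product of the mollification of $\sqrt G$ with a time cut-off that is supported in
$(t_1+2,t_2-2)$ and equals $1$ on $(t_1+5,t_2-5)$. Its derivatives are
$O((\delta+1_{S\setminus S'})\sqrt G)$. Therefore
$$(\partial_t^2-\partial_y^2-\partial_t\partial_y^2)(\chi b)
=\sum_{i\le1,\,j\le2}\partial_t^i\partial_y^jF_{ij}\with
|F_{ij}|\lesssim(\delta+1_{S\setminus S'})\sqrt G\,|b|.$$
The symbol $k^2-\omega^2+i\omega k^2$ of the left-hand side vanishes only at the
origin. Outside the ball of radius $r$, its modulus is at least
$C_r^{-1}(1+|\omega|)(1+k^2)$. Plancherel's theorem gives
$$\|\Delta_h(\chi b)\|_{L^2}\le10r\|\chi b\|_{L^2}+C_r\sum\|F_{ij}\|_{L^2}.$$
Since $\Delta_h\chi=O(\delta\sqrt G)$ on $S'$, it remains to choose $r$ and then
$\delta$ small.
\end{proof}

Let $\|F\|_G^2:=\iint_SGF^2$ and $d_2:=|\wt U_{yy}|+|\wt U_{yyy}|$. Let $\cB$ be the
integral of $Gd^2$ over the points within distance $40$ of $\partial S$, with $G$
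extended as constant in time outside $S$. If $\delta$ is small enough, then
\begin{align}
\|a-\bar a\|_G^2&\lesssim\|\wt a-\bar a\|_G^2
+\iint_{S\setminus S'}G|a-\bar a|^2,\label{eq:W1}\\
\|d\|_G^2&\lesssim\|\wt U_y\|_G^2+\cB,\label{eq:W2}\\
\|d_2\|_G^2&\lesssim\theta\|d\|_G^2+C_\theta\cB.\label{eq:W3}
\end{align}
Indeed, $b-\wt b$ is an average of increments of $b$. The lemma with $\theta=1/4$ thus
bounds $\|b\|_G$ by $\|\wt b\|_G$, up to the boundary term, which is \eqref{eq:W1}.
Next, $\|d\|_G^2$ is comparable to $\sup_{|h|\le10}\|\Delta_ha\|_G^2$, up to $O(\cB)$.
Taking $b=\Delta_ha$ and using $\wt a_t=\wt v_y$ gives \eqref{eq:W2}. Finally, as the
mollifier is $\varphi_0*\varphi_0$, the derivatives of $\wt a$ of order at least two
are integrals of second increments $\Delta_h\Delta_{h'}a$. This gives \eqref{eq:W3}.

\subsection{Flat sets}

Let $0<\la\le4M$, and let $\bar U=(\bar a,\bar v)$ be a constant state whose Riemann
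invariants satisfy $|\bar w|,|\bar z|\le M$. We say that a set is
\emph{$(\bar U,\la)$-flat}, or just \emph{flat}, if $w$ and $z$ are defined on its
$\la^{-2}$-neighborhood and satisfy there
$$|w-\bar w|\le\la\andf|z-\bar z|\le\la.$$
We write $A\lessapprox A'$, or $A=O^*(A')$, if $|A|\le C|\log\la|^CA'$. We also set
$$\bar c=c(\bar a),\qquad\bar\kappa=\kappa(\bar a),\qquad
\gamma=-\frac{c'(\bar a)}{2\bar c}\cdotp$$
Note that $\gamma$ is bounded from below by a positive constant.

\begin{lem}\label{l:flat}
Within distance $100$ of a flat set, $d\lessapprox\la^2$ and
$|\wt U_{yy}|\lessapprox\la^3$.
\end{lem}
\begin{proof}
Each step below shrinks the neighborhood by at most $\la^{-2}/10$. Apply \eqref{eq:W1}
and \eqref{eq:W2} with $G=e^{-\delta|\cdot-X|}$, on the strip of height $2/\la$
centered at $X$. We get
$$\|a-\bar a\|_{L^2(\cQ_3(X))}\lesssim\la\andf
d(X)\lesssim\sup_{\cQ_{1/\la}(X)}|\wt U_y|+\la^{10}.$$
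Let $\cA$ be the operator of the system linearized at $\bar U$. The function
$V=\wt U-\bar U$ solves
\begin{equation}\label{eq:duhamel}
V_t=\cA V+(0,F_y)\with F=\wt{F_1(a)}+\partial_t\wt{F_2(a)},
\end{equation}
where $F_1$ and $F_2$ are the remainders in the first order Taylor expansions of
$\Sigma$ and $B$ at $\bar a$. The derivatives of $V$ are $O(\la)$, and those of $F$ are
$O(\la^2)$, order zero included. Inequality \eqref{eq:interior} of the Appendix with
$L=\la^{-2}/100$ gives $V_y=O^*(\la^2)$, hence $d\lessapprox\la^2$. It follows that
the derivatives of $V_y$ are $O^*(\la^2)$ and that those of $F_y$ are
$O(\la d)=O^*(\la^3)$. We conclude by applying \eqref{eq:interior} to $V_y$.
\end{proof}

On a flat set, we use the linear combinations
$$f:=\bar c(\wt a-\bar a)+\wt v-\bar v\andf g:=\bar c(\wt a-\bar a)-\wt v+\bar v.$$
They satisfy $f=w-\bar w+O(\la^2)$, $g=z-\bar z+O(\la^2)$ and
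$c=\bar c-\gamma(f+g)+O(\la^2)$. By Lemmas \ref{l:d} and \ref{l:flat}, we have, with
$N:=F+2\bar\kappa\wt v_y$,
\begin{equation}\label{eq:fg}
\begin{gathered}
f_t-\bar cf_y=N_y,\qquad g_t+\bar cg_y=-N_y,\\
N=-\frac\gamma2(f+g)^2+\bar\kappa(f_y-g_y)+O^*(\la^3)=O^*(\la^2),\qquad N_y=O^*(\la^3).
\end{gathered}
\end{equation}
Consider next the relative energy and its flux,
$$e:=\frac12(v-\bar v)^2+\int_{\bar a}^a(\Sigma-\Sigma(\bar a)),\qquad
q:=(v-\bar v)(\sigma-\Sigma(\bar a)),$$
and let $\cD\ge0$ be the mollification of the dissipation $\nu(a)v_y^2$. The same
lemmas give
\begin{equation}\label{eq:energy}
\begin{gathered}
\wt e_t-\wt q_y=-\cD,\qquad \wt e_y=O^*(\la^3),\\
\wt e=\frac14(f^2+g^2)+O^*(\la^3),\qquad\wt q=\frac{\bar c}4(f^2-g^2)+O^*(\la^3).
\end{gathered}
\end{equation}
We write $\cD(\Omega)=\iint_\Omega\cD$. By the divergence theorem,
\begin{equation}\label{eq:diam}
\cD(\Omega)\lesssim\la^2\,{\rm diam}\,\Omega\quad\hbox{for every convex flat set }\Omega.
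\end{equation}


\section{Comparison with the Burgers equation}\label{s:burgers}

\subsection{The approximate equation}

We work in a convex flat set. Let $x_\pm:=\bar ct\pm y$ be the characteristic
coordinates. By \eqref{eq:fg}, there are potentials $\phi$ and $\psi$ such that
\begin{equation}\label{eq:potentials}
\phi_y=f,\quad\phi_t-\bar c\phi_y=N,\qquad\psi_y=g,\quad\psi_t+\bar c\psi_y=-N.
\end{equation}
The terms $g^2$ and $g_y$ can be removed from the flux of $f$. Indeed, by
\eqref{eq:fg} and \eqref{eq:energy}, the function
$f^\sharp:=f-\frac\gamma{\bar c}\wt e-\frac{\bar\kappa}{2\bar c}g_y$ satisfies
\begin{equation}\label{eq:sharp}
f^\sharp_t-\bar cf^\sharp_y+\Bigl(\frac\gamma2f^2+\gamma fg-\bar\kappa f_y\Bigr)_y=E_y
\with E=\frac\gamma{\bar c}\int^y\cD\,dy'+O^*(\la^3).
\end{equation}
On a region $\Omega$ of height $T$ whose horizontal sections are intervals, we let the
primitive of $\cD$ start at the left side. Then
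\begin{equation}\label{eq:E}
\int\sup_y|E|\,dt\lessapprox\cE(\Omega):=\la^3T+\cD(\Omega).
\end{equation}
The term $fg$ is removed by a change of variable. Set
$$\xi:=x_++\frac\gamma{2\bar c}\psi\andf u:=f^\sharp/\xi_y.$$
(The Eulerian velocity will not appear again.) The function $\xi-x_+$ is
$C\la$-Lipschitz, and
$$\xi_t-\bar c\xi_y=-\gamma g+O^*(\la^2),\qquad u=w-\bar w+O^*(\la^2),\qquad
u_\xi=f_y+O^*(\la^3).$$
A conservation law with density $f^\sharp$ and flux $j$ has, in the variables
$(t,\xi)$, density $u$ and flux $j+u\xi_t$. After modifying $E$ by $O^*(\la^3)$, we
therefore obtain
\begin{equation}\label{eq:burgers}
u_t+\Bigl(\frac\gamma2u^2-\bar\kappa u_\xi\Bigr)_\xi=E_\xi.
\end{equation}

A \emph{trapezoid} is a region $\Omega=\{t_1\le t\le t_2,\ \xi_l(t)\le\xi\le\xi_r(t)\}$
in our flat set, where $\xi_l<\xi_r$ are affine functions with slopes $s_l\ge s_r$. We
set $\varrho_l=\xi-\xi_l$, $\varrho_r=\xi_r-\xi$ and
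$\varrho=\min(\varrho_l,\varrho_r)$. We fix a constant $C_*$ that is large compared
with the bounds for $\gamma|u|/\la$ and $|\nabla(\xi-x_+)|/\la$, and call the trapezoid
\emph{standard} if $s_l=-s_r=C_*\la$.

Let $\wh u$ be the solution of \eqref{eq:burgers} with $E=0$ that equals $u$ on the
base and on the lateral sides of $\Omega$. By the maximum principle,
$|\wh u|\le\sup|u|\lesssim\la$.

\begin{lem}\label{l:burgers}
The following properties hold.
\begin{enumerate}
\item[(i)] For every horizontal segment $I\subset\Omega$,
$\ \int_I(w-\bar w-\wh u)\,dy=O^*(\cE(\Omega)+\la^2|I|)$.
\item[(ii)] Wherever $s_r\le\gamma\wh u\le s_l$, we have
$\wh u_\xi\le C((t-t_1)^{-1}+\varrho^{-2})$.
\item[(iii)] If $\Omega$ is standard, then {\rm(ii)} applies everywhere, and
$|\wh u|\le\sup_{t=t_1}|u|+C\la e^{-\la\varrho/\bar\kappa}$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $u-\wh u$ has a potential $\Psi$ that vanishes on the base and satisfies
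\begin{equation}\label{eq:Psi}
\Psi_\xi=u-\wh u,\qquad
\Psi_t+\gamma\wh u\Psi_\xi+\frac\gamma2\Psi_\xi^2-\bar\kappa\Psi_{\xi\xi}=E.
\end{equation}
As $\Psi_\xi=0$ on the lateral sides, the maximum principle and \eqref{eq:E} give
$\Psi=O^*(\cE(\Omega))$. This implies (i).

Property (ii) is a local form of Oleinik's inequality \cite{Oleinik}, in the spirit of
Li and Yau \cite{LiYau}. By scaling, we may take $\gamma=\bar\kappa=1$. Let
$\cL=\partial_t+\wh u\partial_\xi-\partial_\xi^2$ and $n=\wh u_\xi$, so that
$\cL n=-n^2$. Let $H$ be an even mollification of
$\frac14{\rm dist}(\cdot,[s_r,s_l])^2$. It lies above that function, and $H''\le1/2$,
so that $\cL H(\wh u)\ge-n^2/2$. Put
$h=K((t-t_1)^{-1}+\varrho_l^{-2}+\varrho_r^{-2})$. At a first point where
$n=H(\wh u)+h$, we would have
$$\frac{n^2}2\le-\cL h\le\frac K{(t-t_1)^2}
+\sum_{i=l,r}\Bigl(\frac{4K\sqrt{H(\wh u)}}{\varrho_i^3}+\frac{6K}{\varrho_i^4}\Bigr)
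\le\Bigl(\frac{13}K+\frac8{\sqrt K}\Bigr)n^2.$$
This is impossible if $K$ is large. Hence $n\le H(\wh u)+h$, and (ii) follows on
removing the mollification.

For (iii), observe that $e^{-\la\varrho_l/\bar\kappa}$ and
$e^{-\la\varrho_r/\bar\kappa}$ are supersolutions for the operator
$\partial_t+\gamma\wh u\partial_\xi-\bar\kappa\partial_\xi^2$.
\end{proof}

\subsection{The dissipation near a characteristic}

On a trapezoid of height $T$ and width $\la T$, Lemma \ref{l:burgers} is useful only if
$\cE(\Omega)\ll\la^2T$. So we have to improve on \eqref{eq:diam}. Define the cone and
the tube
\begin{align*}
\cC(X,T)&:=X+\{-T\le t\le0,\ x_+\le\la T,\ x_-\le\la T\},\\
\Gamma(X,T)&:=X+\{-T/4\le t\le0,\ |x_+|\le\la T/2\}\subset\cC(X,T).
\end{align*}

\begin{lem}\label{l:slab}
Let $T\ge\la^{-2}$, and let $\cK$ be a convex flat set containing $\cC(X,T)$. Then the
\emph{slab}
$$\Pi:=\cK\cap\bigl(X+\{-T/4\le t\le0,\ -\la^{2/3}T\le x_+\le\la T/2\}\bigr)$$
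satisfies $\cD(\Pi)\lessapprox\la^{7/3}T$. In particular,
$\cE(\Gamma(X,T))\lessapprox\la^{7/3}T$.
\end{lem}
\begin{proof}
We take $X=0$ and prove the mirror statement, in which $\Pi$ is defined with $x_-$
instead of $x_+$. Let $\theta=\la^{2/3}$, $\ell=\la^{4/3}T$ and
$J=[-3T/5,-\theta T]$. By \eqref{eq:diam}, the part of $\Pi$ where $x_+\ge-2\theta T$
contributes $O(\la^2\theta T)$. To treat the rest, we show that the waves that enter it
carry little energy at scales below $\ell$.

Cut the window $\cW=\{x_+\in J,\ -3\theta T\le x_-\le-2\theta T\}$ into $O(1/\la)$
pieces $\cW_i$, on each of which $x_+$ ranges over an interval of length about
$\la T$. Let $\Omega_i$ be a standard trapezoid of height $T/4$ and width $O(\la T)$,
whose top is at the last time of $\cW_i$, and such that $\varrho\ge\la T$ on $\cW_i$.
These trapezoids lie in $\cC(0,T)$ and have bounded overlap. Hence
$\sum_i\cE(\Omega_i)\lesssim\la^2T$, by \eqref{eq:diam}.

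In the upper half of $\Omega_i$, Lemma \ref{l:burgers} (ii) gives
$\int|\wh u_\xi|\,d\xi\lesssim\la$ on each section of $\{\varrho\ge\la T/4\}$.
Multiply \eqref{eq:Psi} by a cut-off function of $\xi$ of scale $\la T$, and integrate
by parts over this upper half. Since $\Psi=O^*(\cE(\Omega_i))$ and $\la^2T\ge1$, we get
$$\iint(u-\wh u)^2\lessapprox\la T\,\cE(\Omega_i)$$
on the horizontal $\ell$-neighborhood of $\cW_i$. As $\cW_i$ has height $O(\theta T)$,
summing over $i$ gives, for $|h|\le\ell$,
$$\iint_\cW|f(t,y+h)-f(t,y)|^2\lessapprox\la^3T^2+\la^{-1}\cdot\la^2\ell\cdot\theta T
+\la^4T^2\lesssim\la^3T^2.$$
Let the subscript $\ell$ denote mollification in $y$ at scale $\ell$, and put
$K=(f^2)_\ell-(f_\ell)^2\ge0$. By the last inequality, there is
$x_0\in[-3\theta T,-2\theta T]$ such that
$\int_JK\,dx_+\lessapprox\la^3T/\theta$ on the line $x_-=x_0$.

By \eqref{eq:fg} and \eqref{eq:energy},
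$$\Bigl(\wt e_\ell-\frac14(f_\ell)^2\Bigr)_t-\Bigl(\wt q_\ell-\frac{\bar c}4(f_\ell)^2\Bigr)_y
=-\cD_\ell-\frac12f_\ell\,\partial_yN_\ell=-\cD_\ell+O^*(\la^3/\ell).$$
Integrate this over $\{x_+\in J,\ x_0\le x_-\le3\la T/4\}$. The flux across the lines
$x_-={\rm const}$ is a positive multiple of $K+O^*(\la^3)$, so that the outgoing term
has the good sign, up to $O^*(\la^3T)$. The two short sides contribute
$O(\la^2\theta T)$. Therefore
$$\cD(\Pi)\lessapprox\la^3T/\theta+\la^2\theta T+\la^3\theta T^2/\ell
\lesssim\la^{7/3}T.\qedhere$$
\end{proof}

\subsection{One-sided averages}

We denote by $\langle w\rangle_I$ the mean of $w$ on a segment $I$. For $X=(t,y)$, we
denote by $w_x^-(X)$ and $w_x^+(X)$ the means of $w(t,\cdot)$ on $[y-x,y]$ and on
$[y,y+x]$.

\begin{lem}\label{l:means}
Let $\cC(X,T)$ be flat, with $T\ge\la^{-2}$, and let $0<x\le\la T/200$. Let $I$ and
$I'$ be segments of length at least $x/2$ on the horizontal line through $X$, within
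distance $10x$ of $X$. If neither endpoint of $I'$ is to the left of the corresponding
endpoint of $I$, then
\begin{equation}\label{eq:onestep}
\langle w\rangle_{I'}\le\langle w\rangle_I+Cx/T+O^*(\la^{7/6}).
\end{equation}
Consequently, for $0<x'\le x$, we have at $X$
\begin{equation}\label{eq:telescope}
\max\bigl(w^-_{x'}-w^-_x,\ w^+_x-w^+_{x'}\bigr)\le C_1x/T+O^*(\la^{7/6})\log(2x/x').
\end{equation}
\end{lem}
\begin{proof}
The tube $\Gamma(X,T)$ contains a standard trapezoid of height $T/C$ whose top is
centered at $X$ and has length $\la T/2$. By Lemmas \ref{l:burgers} and \ref{l:slab},
$$\langle w\rangle_{I'}-\langle w\rangle_I\le Cx/T+O^*(\la^{7/3}T/x+\la^2).$$
This proves \eqref{eq:onestep} if $x\ge\la^{7/6}T$. If
$\la^{-5/6}\le x\le\la^{7/6}T$, we use the smaller cone $\cC(X,\la^{-7/6}x)$ instead.
If $x\le\la^{-5/6}$, we use $w_y=O^*(\la^2)$. Summing over dyadic lengths gives
\eqref{eq:telescope}.
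\end{proof}


\section{Pointwise bounds}\label{s:pointwise}

The aim of this section is to get rid of the logarithm in \eqref{eq:telescope}. We
assume that $\cC(X,T)$ is $(\bar U,\la)$-flat with $T\ge\la^{-2}$, and consider, for
$\omega\in(0,1]$, the condition
\begin{equation}\label{eq:coarse}
\Bigl|\int_I(w-\bar w)\,dy\Bigr|\le\omega\la^2T
\quad\hbox{for all horizontal segments }I\subset\Gamma(X,T).
\end{equation}

\begin{prop}\label{p:lower}
If \eqref{eq:coarse} holds, then $w(X)-\bar w\ge-C\sqrt\omega\,\la-O^*(\la^{7/6})$.
\end{prop}

\begin{prop}\label{p:upper}
For $0<x\le\la T/200$, we have $w(X)\le w_x^-(X)+C_1x/T+\la^{14/13}$.
\end{prop}

Taking $x=\sqrt\omega\,\la T/200$, we see that at any point where Proposition
\ref{p:upper} is known,
\begin{equation}\label{eq:PW}
\eqref{eq:coarse}\quad\hbox{implies}\quad|w(X)-\bar w|\le C\sqrt\omega\,\la+\la^{14/13}.
\end{equation}

\subsection{The lower bound}

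We prove Proposition \ref{p:lower}. If $T\le\la^{-5}$, it follows from
\eqref{eq:telescope} with $x=\sqrt\omega\,\la T/200$ and $x'=\min(1,x)$. So we assume
that $T\ge\la^{-5}$. We take $X=0$ and work on $[t_1,0]\times\R$, where
$t_1=-\theta_0T$ and $\theta_0$ is a small constant.

The plan is to construct a probability density $G(t,\cdot)$ that follows the backward
characteristic from $X$. We show that the mean of $w$ against $G$ is almost
nondecreasing in time, and that it is close to $\bar w$ at some earlier time.

\subsubsection*{Step 1: the weight}
Let $\delta$ be a small constant, to be fixed in Step 2, and let $M\ll\delta^2$. Take a
smooth function $\vartheta$ supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Set
$$J(p,t,y):=\bar\kappa p-\bar c+\vartheta(p/\delta)\bigl((\kappa-\bar\kappa)p-(c-\bar c)\bigr).$$
With $s=-t$ and $\ell=\la^{-2/3}$, we solve
\begin{equation}\label{eq:G}
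G_s=(GJ)_y,\qquad p=G_y/G,\qquad G|_{s=0}=\frac1{\pi\ell\cosh(y/\ell)}\cdotp
\end{equation}
Denoting by $J_p$ and $J_y$ the partial derivatives of $J$, this amounts to
$$(\log G)_s=J_pp_y+pJ+J_y\andf p_s=(J_pp_y+pJ+J_y)_y.$$
Here $J_p\ge1/4$ and $J_y=O(d)$. Because of the cut-off, the constants $\pm\delta$
solve the equation for $p$, so that $|p|\le\delta$. The equation for $p/\delta$ is
uniformly parabolic, and its coefficients and initial datum have derivatives bounded
independently of $\delta$. By the theory of quasilinear parabolic equations
\cite[Chap.~V]{LSU}, its bounded solution is global, with uniformly bounded
derivatives. Thus $G$ is a smooth probability density that decays exponentially in
$y$, and
\begin{equation}\label{eq:loglip}
|\nabla G|\le C\delta G.
\end{equation}

We need two more properties of $G$. The first one comes from the computation of the
Fisher information along the heat flow, as in McKean \cite{McKean}. Integrations by
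parts give
$$\frac d{ds}\int Gp^2=-2\int G(J_pp_y+J_y)p_y\andf\int Gp^4=-3\int Gp^2p_y.$$
The second identity implies $\int Gp^4\le9\int Gp_y^2$. Hence, on any strip
$S=(t,0)\times\R$,
\begin{equation}\label{eq:fisher}
\|p_y\|_G^2+\|p^2\|_G^2\lesssim\ell^{-2}+\|d\|_G^2,
\end{equation}
with a constant independent of $\delta$.

The second property is localization. Let $\zeta_0$ be smooth and nondecreasing, equal
to $0$ on $(-\infty,1/8]$ and to $1$ on $[1/6,\infty)$. Put
$\zeta=\zeta_0((|x_+|-C\la s)/(\la T))$. If $\theta_0$ is small, then $\zeta=1$ for
$|x_+|\ge\la T/4$. In $\Gamma(0,T)$ we have $J=\bar\kappa p-\bar c+O(\la)$. So, for a
large enough $C$,
$$\frac d{ds}\int G\zeta\le\bar\kappa\int G\zeta_{yy}\lesssim(\la T)^{-2}.$$
As $T\ge\la^{-5}$, we conclude that
\begin{equation}\label{eq:tail}
\int_{|x_+|\ge\la T/4}G\,dy\lesssim\la^3\quad\hbox{for }\ t_1\le t\le0.
\end{equation}
By Lemma \ref{l:flat}, the boundary term in \eqref{eq:W2} and \eqref{eq:W3} thus
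satisfies $\cB\lesssim\la^3$.

\subsubsection*{Step 2: almost monotonicity}
Let $\cL=\partial_t-c\partial_y-\kappa\partial_y^2$ and $k=-\kappa/(2c)$. We use
\eqref{eq:riemann} together with the identities $2c\,\wt a_y=w_y+z_y$ and
$\wt a_t-c\,\wt a_y=-z_y$. They give
\begin{align*}
\cL w&=-\kappa z_{yy}+\frac{\kappa'}{2c}(w_y^2-z_y^2)+R_y,\\
\cL(kz_y)&=\kappa z_{yy}-k'z_y^2-\frac{kc'}{2c}(w_y+z_y)z_y-k\kappa w_{yyy}-kR_{yy}
+O(dd_2+d^3).
\end{align*}
In the second line, the two terms containing $z_{yyy}$ have cancelled. Hence
$Z:=w-\bar w+kz_y$ satisfies
\begin{equation}\label{eq:Z}
\cL Z=-\frac{\kappa c'}{4c^2}z_y^2-k\kappa w_{yyy}+R_y-kR_{yy}
+O\bigl(w_y^2+|w_yz_y|+dd_2+d^3\bigr).
\end{equation}
The coefficient of $z_y^2$ is positive. This is the convexity behind the invariant
regions of \cite{CCS}. To gain $w_y^2$ as well, we use $W:=Z-\beta Z^2$, with $\beta$
large and $\beta M\ll1$. We have
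\begin{gather*}
\cL W=(1-2\beta Z)\cL Z+2\beta\kappa Z_y^2,\qquad Z_y=w_y+O(d_2+d^2),\\
\frac d{dt}\int GW=\int G\,\cL W+\int G(J+c-\kappa p-\kappa_y)W_y.
\end{gather*}
Three terms need attention.
\begin{itemize}
\item The function $J+c-\kappa p$ is $O(M)$ and vanishes for $|p|\le\delta/2$. It is
thus bounded by $p^2$.
\item In the terms containing $R$, we integrate by parts once. By Lemma \ref{l:d},
they are bounded by $C_\beta(\delta+M)\int Gd^2$.
\item In the term containing $w_{yyy}$, we integrate by parts twice. As
$G_{yy}=G(p_y+p^2)$, it is bounded by
$C\int G|w_y|(|p_y|+p^2)+C_\beta\int G(\delta d^2+dd_2+d^3)$.
\end{itemize}
By Young's inequality, there is therefore a constant $\gamma_0>0$ with the following
property. Given $\theta_1>0$, if $\beta$ is large and then $\delta$ and $M$ are small,
$$\frac d{dt}\int GW\ge\int G\Bigl(\gamma_0|\wt U_y|^2-\theta_1(p_y^2+p^4+d^2)
-C_{\theta_1}d_2^2\Bigr).$$
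Integrate over $(t,0)$. We fix $\theta_1$ so small that, by \eqref{eq:fisher} and
\eqref{eq:W2}, the second term is absorbed by the first. Then we fix $\delta$ so small
that, by \eqref{eq:loglip} and \eqref{eq:W3}, the third term is absorbed too. We obtain
\begin{equation}\label{eq:mono}
\int GW(0)\,dy\ge\int GW(t)\,dy+C^{-1}\|d\|_G^2-C\la^{4/3},\qquad t_1\le t\le t_1/2.
\end{equation}
Since $|W|\le1$, it also follows from \eqref{eq:fisher} that
$\int_{t_1}^0\int Gp^4\lesssim1$.

\subsubsection*{Step 3: choice of a good time}
On $\Gamma(0,T)$, let $\Phi$ be the potential of the conservation law \eqref{eq:sharp}
such that $\Phi_y=f^\sharp$ and $\Phi(0)=0$. By Lemma \ref{l:slab}, we have
$\int\sup|E|\,dt\lessapprox\la^{7/3}T$ and $\Phi=O^*(\la^2T)$.

By \eqref{eq:coarse}, $\Phi$ oscillates by at most $\omega\la^2T+O^*(\la^3T)$ on each
horizontal section. In the variables $(t,\xi)$, we have
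$\Phi_t\le\bar\kappa u_\xi+E$. Averaging this over an interval of $\xi$ of length
$\la T/2$ and integrating in time, we get
\begin{equation}\label{eq:drop}
\sup\Phi(0,\cdot)-\inf\Phi(t_1,\cdot)\le2\omega\la^2T+O^*(\la^{7/3}T).
\end{equation}
On the other hand, in the variables $(t,y)$,
$$\Phi_t-c\Phi_y-\bar\kappa\Phi_{yy}=\frac\gamma2f^2+E+O^*(\la^3)\andf
J=\bar\kappa p-c+O(\la|p|).$$
Let $\chi$ be a cut-off function of $x_+/(\la T)$, equal to $1$ for
$|x_+|\le\la T/4$ and to $0$ for $|x_+|\ge\la T/2$. Using \eqref{eq:G}, and
\eqref{eq:tail} for the terms in which $\chi$ is differentiated, we find
$$\frac d{dt}\int G\chi\Phi=\frac\gamma2\int G\chi f^2
+O^*\Bigl(\sup|E|+\la^3+\la^2\int G|p|\Bigr).$$
By Step 2, $\iint G|p|\lesssim T^{3/4}\le\la T$. Together with \eqref{eq:drop} and
\eqref{eq:tail}, this provides a time $t\in[t_1,t_1/2]$ at which
$\int G\chi f^2\le C\omega\la^2+O^*(\la^{7/3})$. As $W=f+O^*(\la^2)$ in the tube, we
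have at that time
$$\int GW(t)\,dy\ge-C\sqrt\omega\,\la-O^*(\la^{7/6}).$$
Finally, $\int GW(0)\,dy=w(0)-\bar w+O^*(\ell\la^2)$. So \eqref{eq:mono} completes the
proof of Proposition \ref{p:lower}. \qed

\subsection{Improvement of flatness}

Proposition \ref{p:upper} will be proved by induction on time, in steps of length one.
It is vacuous near the initial time of the strip. \emph{So we fix $X=0$, and assume
that Proposition \ref{p:upper} and its mirror image hold at all points with $t\le-1$,
for all admissible $\bar U$, $\la$ and $T$.} Then \eqref{eq:PW} is available at these
points.

We write $\tau=-t$ and follow the solution along the axis $y=0$, by means of
$$m(\tau)=(m_+,m_-)(\tau):=\frac1\tau\int_\tau^{2\tau}(w,z)(-s,0)\,ds.$$
Large shocks may converge to $X$ from both sides. The next lemma shows that, if $m$
varies little, they stay outside a sector slightly wider than the backward
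characteristic cone.

\begin{lem}\label{l:sector}
There is a constant $\alpha\in(0,1)$ with the following property. Let $r\ge\la^{-10}$.
Assume that the sector
$$\cK=\{\la^5r\le\tau\le\la^{-5}r,\ |y|\le(\bar c+\alpha\la)\tau\}$$
is $(\bar U,\la)$-flat, and that
$|m(\tau)-(\bar w,\bar z)|\le\la^{13/12}|\log\la|^2$ for $\la^5r\le\tau\le\la^{-5}r$.
Then:
\begin{enumerate}
\item[(a)] $m_\pm(\tau)\le m_\pm(\tau')+O^*(\la^{7/6})$ for $r\le\tau\le\tau'\le2r$;
\item[(b)] $|w-\bar w|,\,|z-\bar z|\le\la/20$ on
$\{r\le\tau\le2r,\ |y|\le(\bar c+\alpha\la/5)\tau\}$.
\end{enumerate}
\end{lem}
\begin{proof}
By symmetry, it suffices to consider $w$. The notation $o(\cdot)$ refers to
$\la\to0$, uniformly in everything else but $\alpha$. The constants in $O^*$ may depend
on $\alpha$, but those denoted by $C$ do not. Note that the sides of $\cK$ are the
lines $x_\pm=\alpha\la\tau$.

\subsubsection*{Step 1: the potentials and the dissipation}
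Let $\phi$ and $\psi$ vanish at $(-\la^5r,0)$. By \eqref{eq:potentials},
\begin{equation}\label{eq:axis}
\phi(-\tau,0)-\phi(-2\tau,0)=\bar c\tau\bigl(m_+(\tau)-\bar w+O^*(\la^2)\bigr).
\end{equation}
We sum this over dyadic values of $\tau$, and then move away from the axis along the
lines $x_+={\rm const}\le-\la\tau$. To reach the remaining points, we use
$\phi_y=O(\la)$. Treating $\psi$ in the same way, we find that in $\cK$, for
$\la^3r\le\tau\le\la^{-3}r$,
\begin{equation}\label{eq:phi}
\phi=O^*(\la^{13/12}|x_+|+\la^2\tau)\andf\xi=x_++O^*(\la^{13/12}\tau).
\end{equation}
If a point $Y$ in this range of times has $x_\pm\le\frac34\alpha\la\tau$, then
$\cC(Y,\alpha\tau/4)\subset\cK$. We deduce that, for any fixed $A$ and
$\la r\le T\le\la^{-2}r$,
\begin{equation}\label{eq:edge}
\cD\bigl(\cK\cap\{\tau\le T,\ -A\la T\le x_+\le\tfrac34\alpha\la\tau\}\bigr)
\lessapprox\la^{7/3}T.
\end{equation}
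Indeed, \eqref{eq:diam} takes care of the part where $\tau\le\la^{1/3}T$. Each dyadic
part $\{\tau_1\le\tau\le2\tau_1\}$ of the rest has width $O(\la^{2/3}\tau_1)$. It is
thus covered by a bounded number of the slabs of Lemma \ref{l:slab}, associated with
cones of height $\alpha\tau_1/4$.

\subsubsection*{Step 2: the interior of the sector}
Let $Y$ be a point where $\la^2r\le\tau\le30r$, $x_-\le-\tau/10$ and
$h:=-x_+\ge\la^{23/24}\tau/2$. The cone $\cC(Y,h/(100\la))$ lies in $\cK$. For
$x=\la^{1/48}h$, we have $w_x^\pm(Y)-\bar w=O^*(\la^{49/48})$ by \eqref{eq:phi}. So
\eqref{eq:telescope} with $x'=\la^8r$ gives
$$w_{x'}^-(Y)\le\bar w+o(\la)\andf w^+_{x'}(Y)\ge\bar w-o(\la).$$
Hence $w-\bar w$ has mean $o(\la)$ on every horizontal segment of length $\la^8r$ in
this region. Applying \eqref{eq:PW} with $T=\la^6r$ and $\omega=o(1)$, we get
\begin{equation}\label{eq:inner}
w-\bar w=o(\la)\quad\hbox{if}\quad\la r\le\tau\le20r,\quad x_+\le-\la^{23/24}\tau,\quad
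x_-\le-\tau/5.
\end{equation}

\subsubsection*{Step 3: long trapezoids}
Let $\la r\le\tau_0\le10r$, $2\tau_0\le T\le\la^{-2}r$ and
$0<L\le\min(\la T,3\tau_0/2)$. Consider the trapezoid
$$\Omega=\{\tau_0\le\tau\le T,\ -L-C_*\la\tau\le\xi\le\tfrac23\alpha\la\tau\},$$
for which $s_l=C_*\la$ and $s_r=-\frac23\alpha\la$. By \eqref{eq:phi} and
\eqref{eq:edge}, it lies in $\cK$ and $\cE(\Omega)\lessapprox\la^{7/3}T$. Since
$r\ge\la^{-10}$, Lemma \ref{l:burgers} (ii) gives
\begin{equation}\label{eq:trunc}
\partial_y\max(\wh u,s_r/\gamma)\le C/T\quad\hbox{for}\quad\tau=\tau_0,\quad
-L\le x_+\le\tfrac35\alpha\la\tau_0.
\end{equation}

First take $\tau_0=4r$, $L=6r$ and $T=\la^{-7/6}r$. By \eqref{eq:phi} and Lemma
\ref{l:burgers} (i), the mean of $\wh u$ on the part $-\bar cr\le x_+\le-r/2$ of the
top is $o(\la)$. By \eqref{eq:trunc}, we thus have $\wh u>s_r/\gamma$, and so
$\wh u_y\le C/T$, on the part $-L\le x_+\le-\bar cr$. Moreover, for
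$r\le\tau\le2r$, it follows from \eqref{eq:axis}, \eqref{eq:potentials} and Lemma
\ref{l:burgers} (i) that $m_+(\tau)-\bar w$ is, up to $O^*(\la^{7/6})$, the mean of
$\wh u$ on the part $-2\bar c\tau\le x_+\le-\bar c\tau$. This proves (a).

Next take any $\tau_0\in[\la r,10r]$, and let $b=\la^{23/24}\tau_0$, $L=3b$ and
$T=\la^{-1/6}\tau_0$. By \eqref{eq:phi}, the mean of $\wh u$ on $-3b\le x_+\le-2b$ is
$o(\la)$. As $b/T=o(\la)$, \eqref{eq:trunc} gives $\wh u\le o(\la)$ on
$-2b\le x_+\le\frac35\alpha\la\tau_0$. Since $\cE(\Omega)\lessapprox\la^{13/6}\tau_0$,
the means of $w-\bar w$ on subsegments of length $x=\la^{13/12}\tau_0$ are at most
$o(\la)$. We apply Proposition \ref{p:upper} in cones of height $\alpha\tau_0/4$.
Together with \eqref{eq:inner}, this yields
\begin{equation}\label{eq:above}
w-\bar w\le o(\la)\quad\hbox{if}\quad\la r\le\tau\le10r,\quad
x_+\le\tfrac35\alpha\la\tau,\quad x_-\le-\tau/5.
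\end{equation}

\subsubsection*{Step 4: the lower bound near the right side}
A deficit of $w$ near that side would be carried into the sector, and would be seen
on the axis. To make this precise, let $\xi_0\in[-2\la^{23/24}r,0]$ and
$\tau_1=\la^{1/24}r$. For $\tau_1\le\tau\le3r$, set
$$\xi_l=\xi_0-C_*\la(4r-\tau)\andf\xi_r=\xi_0+\tfrac12\alpha\la\tau.$$
By \eqref{eq:above}, there is a constant $u_0=o(\la)$ such that $n:=u_0-u\ge0$ between
these two lines. By \eqref{eq:burgers}, the mass $\cM=\int_{\xi_l}^{\xi_r}n\,d\xi$
satisfies
$$\frac{d\cM}{dt}=\Bigl(\frac\gamma2n^2-\frac{\alpha\la}2n\Bigr)\Big|_{\xi_r}
+\Bigl(C_*\la n-\frac\gamma2n^2\Bigr)\Big|_{\xi_l}
-\bigl[\bar\kappa u_\xi+E\bigr]_{\xi_l}^{\xi_r}+o(\la^2).$$
The first term is at least $-\alpha^2\la^2/(8\gamma)$, and the second one is
nonnegative. The time integral of the term in $E$ is $o(\la^2r)$, by \eqref{eq:edge}
with $T=\la^{-1/24}r$. To handle $u_\xi$, we average over translations of the two lines
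by at most $\la^2r$. This changes $\cM$ by $O(\la^3r)$, and makes the time integral of
the term in $u_\xi$ of size $O(1/\la)=o(\la^2r)$. Finally, $\cM=o(\la^2r)$ at
$\tau=\tau_1$, by \eqref{eq:phi}. Therefore
$$\int_{\xi_l}^{\xi_r}|u|\,d\xi\le C\alpha^2\la^2r+o(\la^2r)\quad\hbox{for }\
r\le\tau\le3r.$$
Now let $Y$ be a point where $r\le\tau\le2r$ and
$-\la^{23/24}\tau\le x_+\le\alpha\la\tau/5$. With $\xi_0=\min(x_+(Y),0)$, the tube
$\Gamma(Y,\alpha r/4)$ lies between the two lines. So \eqref{eq:coarse} holds there
with $\omega=C\alpha$, and \eqref{eq:PW} gives
$|w(Y)-\bar w|\le C\sqrt\alpha\,\la+o(\la)$. We fix $\alpha$ so that
$C\sqrt\alpha\le1/40$.

\subsubsection*{Step 5: the left side}
Finally, let $Y$ be a point where $r\le\tau\le2r$ and
$-\tau/5\le x_-\le\alpha\la\tau/5$. Take the standard trapezoid $\Omega$ whose top is
centered at $Y$ and has length $\alpha\la r/2$, and whose base is at $\tau=5r$. It lies
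in $\{x_\pm\le\frac34\alpha\la\tau\}$ and is covered by a bounded number of slabs, so
that $\cE(\Omega)\lessapprox\la^{7/3}r$. Its base lies in the region of
\eqref{eq:inner}. By Lemma \ref{l:burgers} (iii) and (i), Condition \eqref{eq:coarse}
holds in $\Gamma(Y,\alpha r/4)$ with $\omega=o(1)$. Hence $w(Y)-\bar w=o(\la)$.
Steps 2, 4 and 5 together prove (b).
\end{proof}

\subsection{The upper bound}

We can now prove Proposition \ref{p:upper} at $X=0$. Let us call $\Lambda$ the
amplitude $\la$ in its statement. By \eqref{eq:telescope}, it is enough to show that
\begin{equation}\label{eq:goal}
w(0)\le w_x^-(0)+O^*(\Lambda^{13/12})\quad\hbox{for }\ x\le\Lambda^{7/6}T.
\end{equation}
Since $\nabla w=O^*(\Lambda^2)$, we may assume that $x\ge2$. Define $k_1$ by
$2^{k_1}\le x<2^{k_1+1}$. For $0\le k\le k_1$, set
$$P_k:=\sum_\pm\ \sup_{2^k\le\tau\le\tau'\le2^{k+1}}\bigl(m_\pm(\tau)-m_\pm(\tau')\bigr),
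\qquad V_k:=\sum_\pm\ \mathop{\rm osc}_{[2^k,2^{k+1}]}m_\pm,$$
and let $P:=\sum_kP_k$. Thus $P$ measures the total increase of $m$ as one approaches
$X$. We have $V_k\le2P_k+\sum_\pm(m_\pm(2^{k+1})-m_\pm(2^k))$, whence
\begin{equation}\label{eq:variation}
\sum_kV_k\le2P+4\Lambda.
\end{equation}
By \eqref{eq:potentials}, $m_+(\tau)$ is, up to $O^*(\Lambda^2)$, the mean of
$w(0,\cdot)$ on $[-2\bar c\tau,-\bar c\tau]$. This has two consequences. First,
\eqref{eq:onestep} and its mirror image give
\begin{equation}\label{eq:crude}
P_k\lessapprox\Lambda^{7/6}.
\end{equation}
Second, $w_x^-(0)$ is, up to $O^*(\Lambda^2)$, a convex combination of values of $m_+$
on $(0,2^{k_1+1}]$. As $m_+=w(0)+O^*(\Lambda^2)$ on $(0,1]$, we get
$$w(0)\le w_x^-(0)+P+O^*(\Lambda^2).$$
So it remains to bound $P$.

Let $c_k$ be the sound speed of the state whose Riemann invariants are $m(2^k)$. We say
that $k$ is \emph{$\la$-good} if both components of $(w,z)-m(2^k)$ are bounded by
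$\la/2$ on
$$\{2^k\le\tau\le2^{k+1},\ |y|\le(c_k+2\alpha\la)\tau\}.$$
Put $\la_i=4\min(\Lambda,M)\,10^{-i}$ for $i\ge0$. Then
$\Lambda\le\la_0\le4\Lambda$, and every $k\in[0,k_1]$ is $\la_0$-good. Define
$$Z_i:=\{0,k_1\}\cup\{k:V_k>\la_i^{13/12}\},\qquad
n_i:=\lceil11\log_2(1/\la_i)\rceil,\qquad N_i:=n_0+\dots+n_i.$$
The sets $Z_i$ increase with $i$, and $N_i\lesssim|\log\la_i|^2$. We claim that, for
$k\in[0,k_1]$,
\begin{equation}\label{eq:claim}
{\rm dist}(k,Z_i)>N_i\quad\Longrightarrow\quad
k\hbox{ is $\la_{i+1}$-good}\andf P_k\le C|\log\la_i|^C\la_i^{7/6}.
\end{equation}
We argue by induction on $i$. Every $j$ such that $|j-k|\le n_i$ lies in
$[0,k_1]\setminus Z_i$. It is also $\la_i$-good: this is known if $i=0$, and follows
from ${\rm dist}(j,Z_{i-1})>N_{i-1}$ otherwise. Over this range of scales, $m$ stays
within $(n_i+1)\la_i^{13/12}$ of $m(2^k)$, which is much less than $\alpha\la_i$.
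Moreover, $2^k\ge\la_i^{-11}$ because $0\in Z_i$. Hence Lemma \ref{l:sector} applies
with $r=2^k$, $\la=\la_i$ and $(\bar w,\bar z)=m(2^k)$, and gives \eqref{eq:claim}.

For each $k$, let $i(k)$ be the first $i$ such that ${\rm dist}(k,Z_i)\le N_i$. If
$i(k)=i$, then $P_k\le C|\log\la_i|^C\la_i^{7/6}$. This follows from \eqref{eq:crude}
if $i=0$, and from \eqref{eq:claim} at level $i-1$ otherwise. By \eqref{eq:variation},
the number of such $k$ is at most
$$(2N_i+1)\bigl(2+\la_i^{-13/12}(2P+4\Lambda)\bigr).$$
Consequently,
$$P\le C\sum_{i\ge0}|\log\la_i|^C\bigl(\la_i^{7/6}+\la_i^{1/12}(P+\Lambda)\bigr)
\le C|\log\Lambda|^C\Lambda^{1/12}(P+\Lambda).$$
As $\Lambda\le4M$ is small, we get $P\lessapprox\Lambda^{13/12}$. This proves
\eqref{eq:goal}, with constants that do not depend on the step of the induction.
Since $O^*(\Lambda^{13/12})\le\Lambda^{14/13}$ for small $M$, the induction closes, and
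Proposition \ref{p:upper} is proved. \qed


\section{The proof of global well-posedness}\label{s:GWP}

\subsection{A priori estimates}

We consider a smooth periodic solution of \eqref{eq:sys} whose data have size at most
$\eps$ in $L^\infty\times W^{-1,\infty}$, on a time interval where $a$ is small. We set
$$\cN(T):=\eps+\sup_{1\le t\le T}\|U(t)\|_{L^\infty}.$$

\subsubsection*{Step 1: short times}
Suppose that $v(t_0)=v^\flat+\partial_yW_0$, and let $W=W_0+\int_{t_0}^t\sigma$. As in
the work of Kazhikhov and Hoff \cite{AKM,Hoff}, we recover the specific volume from the
time integral of the effective flux $\sigma$. We have $v=v^\flat+W_y$ and
$$W_t-\nu(a)W_{yy}=\nu(a)v^\flat_y+\Sigma(a),\qquad
B(a)=B(a(t_0))+W-W_0-\int_{t_0}^t\Sigma(a).$$
As $\nu(a)$ is close to $1$, the interior $W^{2,1}_4$ estimate applies to the first
equation, and bounds $W_y$ by Sobolev embedding. Combining it with the maximum
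principle, we get, for $s=t-t_0$ and with all norms in $L^\infty$,
\begin{equation}\label{eq:short}
\|W(t)\|+\sqrt s\,\|W_y(t)\|\lesssim\|W_0\|
+s\Bigl(\|v^\flat_y\|+\sup_{[t_0,t]}\|a\|\Bigr).
\end{equation}
Choose $v^\flat=(1-\partial_y^2)^{-1}v(t_0)$ and $W_0=-v^\flat_y$, so that
$\|v^\flat\|_{W^{1,\infty}}\lesssim\|v(t_0)\|_{W^{-1,\infty}}$. Gronwall's lemma gives,
for $0<s\le3$,
\begin{equation}\label{eq:local}
\|a(t)\|_{L^\infty}+\|v(t)\|_{W^{-1,\infty}}+\sqrt s\,\|v(t)\|_{L^\infty}
\lesssim\|a(t_0)\|_{L^\infty}+\|v(t_0)\|_{W^{-1,\infty}}.
\end{equation}
In particular, $\cN(3)\lesssim\eps$. If $v_0\in L^\infty$ and $t\le1$, we may instead
take for $v^\flat$ the mollification of $v_0$ at scale $\sqrt t$. Then
$\|W_0\|+t\|v^\flat_y\|\lesssim\sqrt t\,\|v_0\|$, and \eqref{eq:short} gives
\eqref{eq:main2} on $[0,1]$.

\subsubsection*{Step 2: removing the mollification}
We claim that, for $T\ge3$,
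\begin{equation}\label{eq:recover}
\cN(T)\lesssim\wt\cN(T):=\eps+\sup_{2\le t\le T-1}\|\wt U(t)\|_{L^\infty}.
\end{equation}
Let $L$ be a large constant, $G=e^{-|y-y_0|/L}$ and $H(t)=\int Ge\,dy$, where $e$ is
the energy relative to $\bar U=0$. The energy identity gives
\begin{equation}\label{eq:H}
H'+\frac12\int G\nu(a)v_y^2\le\frac CLH.
\end{equation}
Let $\cH$ be the supremum of $H(t)$ over $t\in[1,T]$ and $y_0\in\R$. If $t\le L+1$,
then $H(t)\lesssim L\eps^2$. Otherwise, $H(t)$ is bounded by a constant times the mean
of $H$ on $[t-L+30,t-30]$. We estimate that mean by Lemma \ref{l:d}, and by Lemma
\ref{l:low} with $b=a$ and $S=(t-L,t)\times\R$. This gives
$$H(t)\lesssim\frac1L\int_{t-L+25}^{t-25}\int G(|\wt U|^2+d^2)
\lesssim L\,\wt\cN(T)^2+\Bigl(\theta+\frac{C_\theta}L\Bigr)\cH.$$
Fixing $\theta$ small and then $L$ large, we get $\cH\lesssim\wt\cN(T)^2$. In
particular, $\|v(t)\|_{W^{-1,\infty}}\lesssim\wt\cN(T)$.

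For $1\le t\le t'\le\min(t+1,T)$, the function $\int_t^{t'}\sigma$ and its derivative
$v(t')-v(t)$ are $O(\sqrt\cH)$ in $L^2$ of every unit interval, by \eqref{eq:H}. Hence
$\|\int_t^{t'}\sigma\|_{L^\infty}\lesssim\wt\cN(T)$. At fixed $y$, we have
$B(a)_t+kB(a)=\sigma$ with $k=\Sigma(a)/B(a)\in[1/2,2]$. Integrating by parts on unit
time intervals in Duhamel's formula, we get $\|a(t)\|_{L^\infty}\lesssim\wt\cN(T)$.
Now \eqref{eq:local} bounds $v$ in $L^\infty$, which proves \eqref{eq:recover}.

\subsubsection*{Step 3: the perturbative time scale}
Take $\bar U=0$ in \eqref{eq:duhamel}, and use \eqref{eq:semigroup} and
\eqref{eq:recover}. We get
$$\cN(T)\lesssim\cN(T')+\cN(T)^2\sqrt{T-T'},\qquad3\le T'\le T.$$
By continuity, there is a constant $C_0$ such that, for small $m$,
\begin{equation}\label{eq:bridge}
\cN(T')\le m\quad\hbox{and}\quad T-T'\le(C_0m)^{-2}\quad\hbox{imply}\quad\cN(T)\le C_0m.
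\end{equation}

\subsubsection*{Step 4: large times}
Let $M=K\eps$, where $K$ is a large constant and $\eps$ is small in terms of $K$.
Suppose that $\cN$ reaches the value $M/4$ at a first time $T_*$. If $K$ is large,
\eqref{eq:bridge} shows that $T_*>2KM^{-2}$ and that $\cN(2KM^{-2})\lesssim\eps$.

Assumption \eqref{eq:standing} holds on $[1,T_*]\times\R$, and the strip
$\{2M^{-2}\le t\le T_*-2M^{-2}\}$ is $(0,M)$-flat. Let $X$ be a point of this strip
whose time $2T$ is at least $KM^{-2}$. Let $\Omega$ be the standard trapezoid whose top
is centered at $X$ and has length $2MT$, and whose base is at $t=4M^{-2}$. Then
$\cE(\Omega)\lessapprox M^{7/3}T$. Indeed, \eqref{eq:diam} applies to the part where
$t\le M^{1/3}T$, and each dyadic part $\{t_1\le t\le2t_1\}$ of the rest is covered by a
bounded number of slabs associated with cones of height $t_1/2$.

On the base, $|u|\le C\eps+O^*(M^2)$. On $\Gamma(X,T)$, we have
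$M\varrho\ge M^2T/4\ge K/8$. So, by Lemma \ref{l:burgers} (iii) and (i), Condition
\eqref{eq:coarse} holds with $\la=M$ and $\omega=C/K$. Then \eqref{eq:PW} and its
mirror image give $|\wt U(X)|\lesssim K^{-1/2}M$. By \eqref{eq:recover},
$$\cN(T_*-2M^{-2})\lesssim K^{-1/2}M.$$
Applying \eqref{eq:bridge} once more, we get $\cN(T_*)\lesssim K^{-1/2}M$. For large
$K$, this contradicts the definition of $T_*$.

Hence $\cN<K\eps/4$ as long as the solution exists. Together with Step 1, this proves
\eqref{eq:main} and \eqref{eq:main2} for smooth periodic solutions.

\subsection{Stability and uniqueness}

The next statement requires no smallness. Its proof is the $H^{-1}$ argument that is
customary for nonlinear diffusion equations. We denote by $|\cdot|_*$ the norm of
$L^2(e^{-|y|}dy)$, and put $b_0:=\partial_y(1-\partial_y^2)^{-1}v_0\in L^\infty$.

\begin{prop}\label{p:unique}
Consider two solutions on $[0,T]$, and let the prefix $\delta$ denote differences. Then
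$$\int_0^T|\delta a|_*^2\,dt\le C_T\bigl(|\delta a_0|_*^2+|\delta b_0|_*^2\bigr),$$
where $C_T$ depends on $T$ and on a compact subset of $(0,\infty)$ containing the
values of the two specific volumes. Two solutions with the same data coincide.
\end{prop}
\begin{proof}
For each solution, define $Y$ by $Y(0)=0$ and
$Y_t=B(a)-B(a_0)-b_0+\int_0^t\Sigma(a)$. Then \eqref{eq:weak} gives
$a=a_0+tb_0+Y_{yy}$. In particular, $Y$, $Y_t$ and $Y_{yy}$ are bounded. Multiply the
identity $\delta a=\delta a_0+t\,\delta b_0+\delta Y_{yy}$ by $e^{-|y|}\delta Y_t$ and
integrate in $y$. As $\delta a\;\delta B(a)\ge C^{-1}(\delta a)^2$, Young's inequality
gives
$$\frac d{dt}|\delta Y_y|_*^2+C^{-1}|\delta a|_*^2\le
C_T\Bigl(|\delta Y_y|_*^2+\int_0^t|\delta a|_*^2+|\delta a_0|_*^2+|\delta b_0|_*^2\Bigr).$$
The estimate follows from Gronwall's lemma. By \eqref{eq:weak}, $v$ is determined by
$a$ and the data.
\end{proof}

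\subsection{The proof of Theorem \ref{thm:main}}

Only existence remains to be shown. We truncate $a_0$ and
$(1-\partial_y^2)^{-1}v_0$ smoothly to $|y|\le n$, mollify them, and extend them
periodically. This gives smooth periodic data $(a_0^n,v_0^n)$ of size $O(\eps)$ in
$L^\infty\times W^{-1,\infty}$, such that $|a_0^n-a_0|_*+|b_0^n-b_0|_*\to0$. If $v_0$
is bounded, then also $\|v_0^n\|_{L^\infty}\lesssim\|v_0\|_{L^\infty}$.

Smooth periodic data generate a smooth solution, which can be continued as long as the
specific volume stays in a small fixed neighborhood of $\bar\eta$. This is classical
\cite{Kanel,AKM}: the energy identity and the equation $(v-B(a)_y)_t=\Sigma(a)_y$ bound
$a$ in $H^1$, and higher norms follow. By the a priori estimates, the solutions
$(a^n,v^n)$ are thus global and satisfy \eqref{eq:main} uniformly in $n$, as well as
\eqref{eq:main2} if $v_0$ is bounded.

By Proposition \ref{p:unique}, $a^n$ converges in $L^2_{loc}([0,\infty)\times\R)$. By
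\eqref{eq:weak}, $v^n$ then converges in the sense of distributions. The limit
satisfies \eqref{eq:weak} and inherits the bounds. \qed


\section{General pressure laws}\label{s:besov}

We now prove Theorem \ref{thm:besov}. The scheme is that of \cite[Section 2]{D26}. The
difference is that the low frequencies are estimated in $L^p$, which is possible
because one-dimensional sound waves are translations. Write \eqref{eq:sys} as
$$a_t=v_y,\qquad v_t-a_y-v_{yy}=F_y\with F=\Sigma(a)-a+(\nu(a)-1)v_y,$$
and denote by $\|U\|$ the left-hand side of \eqref{eq:besov}. For a given $F$, the
solution of this linear system satisfies
\begin{equation}\label{eq:linbesov}
\|U\|\lesssim\|U_0\|_\cX+\|F\|_{L^1(\R_+;\dot B^{1/p}_{p,1})}.
\end{equation}
For the blocks $j>j_0$, we follow \cite{Haspot,D26} and use the effective velocity
$\omega=v+\partial_y^{-1}a$. It satisfies
$$\omega_t-\omega_{yy}=F_y+\omega-\partial_y^{-1}a\andf a_t+a=\omega_y.$$
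We apply the $L^p$ estimate for the heat flow on dyadic blocks \cite[Lemma 2.4]{BCD} to
the first equation, and integrate the second one. The term $\omega-\partial_y^{-1}a$ is
absorbed if $j_0$ is large. For the blocks $j\le j_0$, we use \eqref{eq:dyadic} and
Duhamel's formula. Summing over $j$ gives \eqref{eq:linbesov}.

By interpolation, $\|U\|$ controls $a$ in
$(L^2\cap L^\infty)(\R_+;\dot B^{1/p}_{p,1})$. It also controls $v_y$ in
$L^1(\R_+;\dot B^{1/p}_{p,1})$. For $p<\infty$, the space $\dot B^{1/p}_{p,1}$ is an
algebra, embedded in $L^\infty$ and stable under smooth functions vanishing at $0$
\cite[Chap.~2]{BCD}. Hence, for small $U$ and $U'$,
$$\|F(U)-F(U')\|_{L^1(\R_+;\dot B^{1/p}_{p,1})}\lesssim(\|U\|+\|U'\|)\,\|U-U'\|.$$
The contraction mapping theorem provides a solution in $\cC(\R_+;\cX)$ that satisfies
\eqref{eq:besov}. It is unique by Proposition \ref{p:unique}, whose proof did not use
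\eqref{eq:GNL}. \qed


\section{Appendix}

We prove here the linear estimates used above; much finer ones may be found in
\cite{LZ}. Let $\cA(a,v)=(v_y,\bar c^2a_y+2\bar\kappa v_{yy})$, with $\bar c$ and
$2\bar\kappa$ close to $1$. Then
\begin{equation}\label{eq:semigroup}
\|\partial_y^ne^{t\cA}V\|_{L^\infty}\lesssim(1+t)^{-n/2}\|V\|_{W^{4,\infty}},
\qquad n=0,1,2.
\end{equation}
Moreover, for each $j_0$, there is a constant $C$ such that
\begin{equation}\label{eq:dyadic}
\|e^{t\cA}\ddj V\|_{L^p}\le Ce^{-4^jt/C}\|\ddj V\|_{L^p},\qquad j\le j_0,\quad
1\le p\le\infty.
\end{equation}
Both rest on the fact that the kernel of a Fourier multiplier $m(k)$ has $L^1$ norm at
most $C\|m\|_{L^2}^{1/2}\|m'\|_{L^2}^{1/2}$.

For small $k$, the symbol $A(k)$ of $\cA$ has smooth spectral projections, and its
eigenvalues are $\pm i\bar ck-\bar\kappa k^2+O(k^3)$. The factors $e^{\pm i\bar ckt}$
are translations, and may be discarded. What is left of each mode is a multiplier such
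that
$$|m|\lesssim e^{-tk^2/C}\andf|m'|\lesssim(1+t|k|)e^{-tk^2/C}.$$
Multiplying it by $k^n$ and a fixed cut-off, or by a dyadic cut-off, gives the low
frequency parts of \eqref{eq:semigroup} and \eqref{eq:dyadic}.

For $k$ away from $0$, the real parts of the eigenvalues are at most $-1/C$, and the
spectral projections are bounded as $|k|\to\infty$. Hence
$|e^{tA(k)}|\lesssim e^{-t/C}$ and, by Duhamel's formula,
$|\partial_ke^{tA(k)}|\lesssim(1+|k|)e^{-t/C}$. After multiplication by
$k^n(1+k^2)^{-2}$, or by one of finitely many dyadic cut-offs, this part of the symbol
is $O(e^{-t/C})$ in $H^1$. This completes the proof of \eqref{eq:semigroup} and
\eqref{eq:dyadic}.
\medbreak
Finally, suppose that $V_t=\cA V+(0,F_y)$ on $\cQ_L(X)$, with $L\ge2$. Let
$\|\cdot\|_5$ be the supremum on this square of the $y$-derivatives of order at most
$5$. If $\chi$ is a cut-off function adapted to the square, then
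$$(\chi V)_t=\cA(\chi V)+(0,(\chi F)_y)+F'\with
\|F'(t)\|_{W^{4,\infty}}\lesssim L^{-1}(\|V\|_5+\|F\|_5).$$
Duhamel's formula and \eqref{eq:semigroup} thus give
\begin{equation}\label{eq:interior}
|V_y(X)|\lesssim L^{-1/2}\|V\|_5+\log L\,\|F\|_5.
\end{equation}


\end{document}
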